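# A Tight Bound for Independent Sets in the Birkhoff Polytope Graph via Matrix Rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Birkhoff graph $B_n$ has the perfect matchings of $K_{n,n}$ as vertices, two being adjacent if their symmetric difference is a single cycle. Kane, Lovett and Rao (FOCS 2017) placed its independence number between $n!/4^n$ and $O(n!/\sqrt2^{\,n})$. Coregliano and Jeronimo improved the upper bound to $O(n!/1.97^n)$, and the correct base remained open.

We show that the base is $4$: the independence number is $n!/4^{n-o(n)}$ and the chromatic number is $4^{n-o(n)}$. The same base governs the perfect matching polytope of $K_{2n}$. As a consequence, maximally recoverable codes for the $n\times n$ grid in characteristic $2$ need fields of size $4^{n-o(n)}$.

The proof starts from the low-rank factorization of the matchings connectivity matrix. We show that its high-order terms are negligible for well-spread families of matchings, using Kronecker powers of a matrix of constant size and a rank bound across random cuts.

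## 1 Introduction

Small rank restricts the combinatorial structure of a matrix. A prominent example is the *matchings connectivity matrix*, which records the pairs of perfect matchings whose union is a Hamiltonian cycle. Its bipartite version has $n!$ rows, but Raz and Spieker [11] showed that its rank is only $\binom{2n-2}{n-1}$. Its small rank modulo $2$ yields fast algorithms for Hamiltonicity [4].

Curticapean, Lindzey and Nederlof [3] turned rank information about this matrix into tight *lower* bounds. They analyze it through representations of the symmetric group, use rank to measure what can cross a separator, and amplify matrices of constant size by Kronecker powers. We also study this matrix through representations, for an extremal problem that they do not consider. It concerns large all-zero submatrices. (All-one submatrices are the subject of nondeterministic communication complexity, see [11, 12].)

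The *Birkhoff graph* $B_n$ is the graph of the polytope of doubly stochastic matrices. Its vertices are the permutations in $S_n$, viewed as perfect matchings of $K_{n,n}$. Two matchings are adjacent if their symmetric difference is one cycle, of any length. The graph $G_n$ is defined in the same way on the perfect matchings of $K_{2n}$.

Kane, Lovett and Rao [7] studied the independence number $\alpha(B_n)$ because of a question on codes for distributed storage [5]. They proved $\alpha(B_n)=O(n!/\sqrt2^{\,n})$ and, for powers of two, constructed independent sets of size $n!/4^n$. Coregliano and Jeronimo [2] added further characters and linear programming to obtain $\alpha(B_n)=O(n!/1.97^n)$. They also gave a proper coloring that improves the construction in lower-order terms. To our knowledge, these are the best previous bounds.

### Our main results

We close the exponential gap.

**Theorem 1.1.** *For every $1<c<4$ there is a constant $C$ such that, for all $n$,*
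$$n!/4^{n-1}\le\alpha(B_n)\le C\cdot n!/c^n.$$
*Both $B_n$ and $G_n$ have independence ratio $4^{-n+o(n)}$ and chromatic number $4^{n+o(n)}$.*

The new part is the upper bound on $\alpha$. We derive it from a more general statement about Hamiltonian cycles. Write $(n)_j=n(n-1)\cdots(n-j+1)$. A random permutation $\sigma\in S_n$ is *$c$-spread* if every matching $F$ of $K_{n,n}$ satisfies
$$\Pr[F\subseteq\sigma]\le 4c^{|F|}/(n)_{|F|}.$$
The leading factor $4$ only serves to absorb parity effects.

**Theorem 1.2.** *For every $1\le c<4$ there are $\gamma>0$ and $n_0$ such that the following holds for $n\ge n_0$. Let $\sigma,\tau\in S_n$ be independent and $c$-spread, and suppose that always $\operatorname{sgn}(\sigma)\operatorname{sgn}(\tau)=(-1)^{n-1}$. Then $\sigma\cup\tau$ is a Hamiltonian cycle with probability at least $\gamma/n$. The statement fails for $c=4$.*

Every Hamiltonian pair satisfies the sign condition. To prove Theorem 1.2, we control the terms in the factorization of the matchings connectivity matrix. Let $P_\sigma$ be the permutation matrix of $\sigma$, and let $\Lambda^kX$ be the matrix of all $k\times k$ minors of $X$. For a random permutation $\sigma$, put
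$$E_k=\mathbb E\,\Lambda^kP_\sigma .$$

**Theorem 1.3.** *For every $1\le c<4$ there are $C,\eta>0$ such that, for every $c$-spread $\sigma\in S_n$ and every $k\le n/2$, the Frobenius norm of $E_k$ satisfies $\|E_k\|_F^2\le C\,2^{-\eta k}$.*

### Cycle-free labelings and codes

A labeling of the edges of $K_{n,n}$ by elements of an abelian group is *cycle-free* if the alternating sum around every simple cycle is nonzero. Gopalan et al. [5] considered codes on an $n\times n$ grid with one parity check per row, one per column, and one global check. They showed that a maximally recoverable code of this kind over $\mathbb F_{2^d}$ gives a cycle-free labeling by $\mathbb F_2^d$.

The bounds above imply $d\ge n/2-O(1)$ [7] and $d\ge0.97n-O(1)$ [2], while $d=3n$ is achievable for powers of two [7].

**Theorem 1.4.** *If $K_{n,n}$ has a cycle-free labeling by an abelian group $\Gamma$, then $|\Gamma|\ge4^{n-o(n)}$. In particular, the codes above require $d\ge(2-o(1))n$.*

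### Proof techniques

#### Theorem 1.3: Decay of the exterior powers

Each exterior power has dimension at most $2^n$. Parseval's identity therefore gives no decay for families of density below $2^{-n}$, which is an obstacle to passing base $2$. We use two arguments instead.

For $k$ up to a small multiple of $n$, we show that a signed matrix of constant size has very small $L^p$ operator norm. We then amplify this bound by Kronecker powers, a step that resembles [3, Section 3].

For linear $k$, we use rank across separators. Averaging a tensor power of the exterior algebra over all permutations of one side of a cut gives a projection of subexponential rank. Hence a vector on which $E_k$ is large must correlate with a product vector across *every* cut. Because of the signs in the exterior algebra, this forces the vector to have a large coordinate. That in turn gives sets $T,S$ for which $\sigma(T)=S$ is too likely when $c<4$.

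Averaging over random cuts is familiar from the product test [6]. The role of the signs is reminiscent of the fermionic de Finetti theorem [8]. We use neither result.

#### Theorem 1.2: The remaining terms form a determinant

By Theorem 1.3, only constantly many terms of the factorization matter. The pinning method [9, 10] approximates their sum by an average of determinants, and a Cheeger-type argument bounds these away from zero.

Passing from an independent set to a pseudorandom subfamily, and then counting Hamiltonian pairs by hook characters, is the strategy of [7]. The term "spread" follows [1].

## 2 Preliminaries and notation

We write $[n]=\{1,\dots,n\}$, and $P_\sigma[i,j]=1$ iff $\sigma(i)=j$. For real matrices, $\langle X,Y\rangle=\operatorname{tr}(XY^T)$. The Frobenius, operator and trace norms are $\|\cdot\|_F$, $\|\cdot\|_{op}$ and $\|\cdot\|_{tr}$. The sum of the absolute values of the entries is $\|\cdot\|_1$. For $\delta\le1/2$, at most $2^{h(\delta)n}$ subsets of $[n]$ have size at most $\delta n$, where $h$ is the binary entropy.

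**Minors:** The entry $\Lambda^kP_\sigma[T,S]=\det P_\sigma[T,S]$ is $\pm1$ if $\sigma(T)=S$, and $0$ otherwise.

**Fact 2.1.** *For $n\times n$ matrices $X,Y$:*

1. $\Lambda^k(XY)=\Lambda^kX\cdot\Lambda^kY$ *and* $\det(I-XY^T)=\sum_k(-1)^k\langle\Lambda^kX,\Lambda^kY\rangle$.
2. $\|\Lambda^kX\|_F^2\le\|X\|_F^{2k}/k!$ *and* $\|\Lambda^kX\|_1\le\|X\|_1^k/k!$.
3. $\|\Lambda^k(X+Y)\|_1\le\sum_i\|\Lambda^iX\|_1\|\Lambda^{k-i}Y\|_1$.

*Proof.* Item 1 is Cauchy–Binet together with the expansion in principal minors. The number $\|\Lambda^kX\|_F^2$ is the $k$-th elementary symmetric function of the squared singular values, which gives the first bound in item 2. The other two bounds follow from the Leibniz and Laplace expansions. ∎

**The matchings connectivity matrix:** Let $\Pi$ be the orthogonal projection of $\mathbb R^n$ onto the vectors with coordinate sum zero. The following is the factorization through hook representations that underlies the rank formula of [11].

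**Fact 2.2.** *For $\sigma,\tau\in S_n$, put $g_k=\langle\Lambda^k(\Pi P_\sigma\Pi),\Lambda^k(\Pi P_\tau\Pi)\rangle$. Then*
$$\sum_{k=0}^{n-1}(-1)^kg_k=\begin{cases}n&\text{if }\sigma\cup\tau\text{ is a Hamiltonian cycle},\\0&\text{otherwise.}\end{cases}$$
*If $\operatorname{sgn}(\sigma)\operatorname{sgn}(\tau)=(-1)^{n-1}$, the summands for $k$ and $n-1-k$ are equal.*

*Proof.* Let $O$ be the restriction of $P_\sigma P_\tau^T$ to the image of $\Pi$. Then $g_k=\operatorname{tr}\Lambda^kO$, and the sum is $\det(I-O)$. If $\tau^{-1}\sigma$ has cycle lengths $\ell_1,\ell_2,\dots$, then $\det(I-xO)=\prod_i(1-x^{\ell_i})/(1-x)$. Let $x\to1$. Finally, $g_{n-1-k}=\det(O)\,g_k$ because $O$ is orthogonal. ∎

**Spread permutations:** The assumption $c<4$ enters our proofs only through the next fact.

**Fact 2.3.** *Let $\sigma$ be $c$-spread, let $T,S\subseteq[n]$, and let $k=\min(|T|,n-|T|)$. Then*
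$$\Pr[\sigma(T)=S]\le4c^k\Big/\binom nk\le4(n+1)(c/4)^k.$$

*Proof.* After complementing, we may assume $|T|=|S|=k$. Sum over the $k!$ bijections $T\to S$, and use $\binom nk\ge\binom{2k}k\ge4^k/(n+1)$. ∎

For $\mathcal E\subseteq S_n$, let $W_{\mathcal E}=\mathbb E[P_\sigma\mid\sigma\in\mathcal E]$. This matrix is doubly stochastic.

**Lemma 2.4.** *Let $\sigma$ be $4$-spread, let $\Pr[\sigma\in\mathcal E]\ge e^{-L}$, and let $\kappa\ge100$. Write $W_{\mathcal E}=W'+W''$, where $W''$ consists of the entries larger than $\kappa/n$. Then*
$$\|W'\|_F^2\le\kappa\qquad\text{and}\qquad\|W''\|_1\le\frac{L+2}{\ln(\kappa/30)}.$$

*Proof.* The first bound holds because $\|W'\|_1\le n$. Let $\mathcal H$ be the support of $W''$ and let $w=\|W''\|_1$, so that $|\mathcal H|\le wn/\kappa$. Put $z=\kappa/11$. Since $(n)_j\ge(n/e)^j$ and $4e<11$,
$$\mathbb E(1+z)^{|\sigma\cap\mathcal H|}=\sum_{F\subseteq\mathcal H}z^{|F|}\Pr[F\subseteq\sigma]\le4e^{\kappa|\mathcal H|/n}\le4e^w.$$
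Conditioned on $\mathcal E$, the mean of $|\sigma\cap\mathcal H|$ is $w$. Jensen's inequality gives $(1+z)^w\le4e^{w+L}$. The claim follows from $(1+z)/e\ge\kappa/30$. ∎

**Pinning:** Conditioning on a few edges makes the others nearly independent [9, 10]. We need the following form.

**Lemma 2.5.** *Fix $j$. For every random $\sigma\in S_n$ there is a distribution on sets $\mathcal E\subseteq S_n$, each with $\Pr[\sigma\in\mathcal E]\ge n^{-2\sqrt n}$, such that*
$$\|E_k-\mathbb E_{\mathcal E}\Lambda^kW_{\mathcal E}\|_1=o(n^k)\qquad\text{for all }k\le j.$$
*The error bound does not depend on the law of $\sigma$.*

*Proof.* Draw $i_1,i_2,\dots\in[n]$ uniformly and independently, and let $e_s=(i_s,\sigma(i_s))$. By exchangeability, the entropies $H_t=H(e_{t+1}\mid e_1,\dots,e_t)$ are nonincreasing. They lie in $[0,2\ln n]$, so some $t\le\sqrt n$ has $H_t-H_{t+j}\le2j\ln n/\sqrt n$.

Let $\mathcal E$ be the set of permutations containing $e_1,\dots,e_t$. Given these edges, each later $e_s$ has law $W_{\mathcal E}/n$. The expected relative entropy of the conditional law of $(e_{t+1},\dots,e_{t+j})$ from $(W_{\mathcal E}/n)^{\otimes j}$ is
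$$\sum_{i=0}^{j-1}(H_t-H_{t+i})=o(1).$$
By Pinsker's inequality, $\|\mathbb EP_\sigma^{\otimes k}-\mathbb EW_{\mathcal E}^{\otimes k}\|_1=o(n^k)$ for $k\le j$. Distinct minors are signed sums over disjoint sets of entries of the tensor power, so the bound passes to $\Lambda^k$.

For fixed $i_1,\dots,i_t$, there are at most $n^{\sqrt n}$ possible sets $\mathcal E$. Those of probability below $n^{-2\sqrt n}$ thus have total probability $o(1)$. Discarding them and renormalizing adds an error of $o(n^k)$. ∎

## 3 A simple coloring

We begin with the easy directions of Theorems 1.1 and 1.2. The halving construction for $B_n$ is essentially that of [2, 7].

**Lemma 3.1.** *We have $\chi(B_n)\le4^{n-1}$ and $\chi(G_n)\le4^{n+o(n)}$.*

*Proof.* Let $n\ge2$ and $a=\lceil n/2\rceil$. A permutation $\sigma$ restricts to bijections on $[a]$ and on its complement. After order-preserving relabeling, these are vertices of $B_a$ and $B_{n-a}$. Color both graphs properly by residues modulo $\chi(B_a)$. Now color $\sigma$ by the set $\sigma([a])$ together with the sum of its two residues.

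If adjacent permutations have the same set $\sigma([a])$, their cycle lies in one half, so exactly one residue changes. The coloring is therefore proper. By induction, it uses at most $\binom na4^{a-1}\le2^{n-1}\cdot2^{n-1}$ colors.

For $G_n$, consider the matchings with no edge leaving a given set of $2a$ vertices. The same sum rule colors them with $\chi(G_a)$ colors. A fixed matching has this property for a random set with probability $\binom na/\binom{2n}{2a}\ge2^{-n}/(n+1)$. By a union bound, some $2^nn^{O(1)}$ sets cover all matchings. Thus $\chi(G_n)\le2^nn^{O(1)}\chi(G_a)$, and we iterate. ∎

The same halving shows that Theorem 1.2 fails for $c=4$. Let $n$ be even. Take $\sigma$ uniform among the even permutations preserving $[n/2]$, and $\tau$ uniform among the odd ones. Their union is never connected.

The factors of $(n)_a/(n/2)_a$ increase, and their product for $a=n/2$ is at most $4^{n/2}$. Hence $(n)_a/(n/2)_a\le4^a$ for all $a\le n/2$. A matching with $a$ and $b$ edges in the two halves therefore appears with probability at most
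$$\frac{2}{(n/2)_a(n/2)_b}\le\frac{2\cdot4^{a+b}}{(n)_{a+b}}.$$
So both permutations are $4$-spread.

## 4 The exterior powers of a spread permutation

This section proves Theorem 1.3. Sections 4.1 and 4.2 treat $k\le n/M$ for an absolute constant $M$, and Section 4.3 treats the remaining values.

### 4.1 An initial matrix of constant size

**Lemma 4.1.** *There is an integer $j\ge2$ such that the following holds for all large $M$. If $\sigma$ is uniform on a set $A\subseteq S_M$ with $|A|\ge e^{-5M}M!$, then $\|E_j\|_1\le100^{-j}\binom Mj$.*

*Proof.* Let $x=1/400$, and choose $\kappa\ge100$ with $6/\ln(\kappa/30)\le x$. There is a constant $C_0$ with $\sqrt{\kappa^i/i!}\le C_0x^i$ for all $i\ge0$. Choose $j\ge2$ with $2^j\ge2C_0$.

Consider a set $\mathcal E$ from Lemma 2.5. The set $A\cap\mathcal E$ has density at least $e^{-5M}M^{-2\sqrt M}$ in $S_M$. Apply Lemma 2.4 to the *uniform* distribution on $S_M$ and the event $A\cap\mathcal E$. For large $M$, this gives $W_{\mathcal E}=W'+W''$ with $\|W'\|_F^2\le\kappa$ and $\|W''\|_1\le xM$.

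By Cauchy–Schwarz and Fact 2.1,
$$\|\Lambda^iW'\|_1\le\binom Mi\sqrt{\kappa^i/i!}\le C_0\frac{(xM)^i}{i!},\qquad\|\Lambda^iW''\|_1\le\frac{(xM)^i}{i!}.$$
Item 3 of that fact yields
$$\|\Lambda^jW_{\mathcal E}\|_1\le C_0\frac{(2xM)^j}{j!}\le\frac12\cdot100^{-j}\frac{M^j}{j!}.$$
Averaging over $\mathcal E$ and adding the error $o(M^j)$ proves the lemma. ∎

For a function $\phi$ on pairs of $j$-subsets of $[M]$, define a function on $S_M$ by
$$(\mathbf K\phi)(\pi)=\binom Mj^{-1}\sum_{T,S}\phi(T,S)\det P_\pi[T,S].$$
All $L^p$ norms below refer to uniform probability measures.

**Lemma 4.2.** *There are constants $M\ge j\ge2$ such that, with $p=M/j$, every $\phi$ satisfies $\|\mathbf K\phi\|_{L^p}\le32^{-j}\|\phi\|_{L^p}$.*

*Proof.* Take $j$ from Lemma 4.1 and $M$ large. Normalize so that $\max|\phi|=1$, which gives $|\mathbf K\phi|\le1$.

The average of $\mathbf K\phi$ over a set $A$ has absolute value at most $\|E_j\|_1/\binom Mj$, where $E_j$ belongs to the uniform distribution on $A$. By Lemma 4.1, each of the sets $\{\mathbf K\phi>100^{-j}\}$ and $\{\mathbf K\phi<-100^{-j}\}$ has density below $e^{-5M}$. Hence
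$$\|\mathbf K\phi\|_{L^p}\le100^{-j}+(2e^{-5M})^{j/M}\le3\cdot100^{-j}.$$
Also $\|\phi\|_{L^p}\ge\binom Mj^{-2/p}\ge M^{-2j^2/M}\ge1/2$ for large $M$. Finally, $6\cdot100^{-j}\le32^{-j}$. ∎

### 4.2 Amplification by Kronecker powers

Fix $j,M,p$ as in Lemma 4.2. Applying that lemma to one coordinate at a time shows that $\mathbf K^{\otimes t}$ has $L^p$ operator norm at most $32^{-jt}$.

**Lemma 4.3.** *If $\sigma\in S_n$ is $4$-spread and $k\le n/M$, then $\|E_k\|_F^2\le16\cdot32^j\cdot2^{-k}$.*

*Proof.* Let $\phi(T,S)$ be the sign of $E_k[T,S]$. For a uniform $k$-set $T$,
$$\binom nk^{-1}\|E_k\|_1=\mathbb E_{\sigma,T}\big[\phi(T,\sigma(T))\det P_\sigma[T,\sigma(T)]\big].\tag{1}$$

Write $k=tj+r$ with $0\le r<j$. We generate $T$ in two steps. First choose uniformly random disjoint sets $Z_0,\dots,Z_t$, where $|Z_0|=r$ and the others have size $M$. Their total size is $m=tM+r\le n$. Then let $T=Z_0\cup T_1\cup\dots\cup T_t$, with independent uniform $j$-sets $T_s\subseteq Z_s$.

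Fix the sets $Z_s$, and let $f(\sigma)$ be the average over $T_1,\dots,T_t$ of the bracket in (1). It depends only on the values of $\sigma$ on $m$ fixed points. For a uniform $\pi\in S_n$, Jensen's inequality and spreadness give
$$|\mathbb Ef(\sigma)|^p\le4^{m+1}\,\mathbb E|f(\pi)|^p.\tag{2}$$

Condition on $\pi|_{Z_0}$ and on the sets $\pi(Z_1),\dots,\pi(Z_t)$. The restrictions $\pi|_{Z_s}$ for $s\ge1$ are now independent uniform bijections, which we identify with elements of $S_M$ in the order-preserving way. Put $S_s=\pi(T_s)$. After reordering its rows and columns, $P_\pi[T,\pi(T)]$ is block diagonal. Its determinant is therefore $\prod_{s\ge1}\det P_\pi[T_s,S_s]$, times a sign that depends only on the sets $T_s,S_s$ and the conditioning.

Absorbing this sign into $\phi$, we obtain $f=\mathbf K^{\otimes t}\tilde\phi$ with $|\tilde\phi|\le1$. Thus $\mathbb E|f(\pi)|^p\le32^{-jtp}$. Since $m/p\le k$, equations (1) and (2) give
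$$\binom nk^{-1}\|E_k\|_1\le4^{k+1}\,32^{j-k}.$$
By Fact 2.3, the entries of $E_k$ have absolute value at most $4^{k+1}/\binom nk$. Multiplying the two bounds proves the lemma. ∎

### 4.3 Rank across a random cut

The exterior algebra $\Lambda\mathbb R^n$ has an orthonormal basis $(e_T)_{T\subseteq[n]}$. Permutations act on it by the algebra automorphisms $\Lambda P_\pi=\bigoplus_k\Lambda^kP_\pi$.

Let $X\subseteq[n]$ have complement $\bar X$. The map $e_a\otimes e_b\mapsto e_a\wedge e_b$ is an isometry from $\Lambda\mathbb R^X\otimes\Lambda\mathbb R^{\bar X}$ onto $\Lambda\mathbb R^n$. It respects the action of the permutations that preserve $X$. Under this identification, a vector $v$ becomes the matrix
$$v_X[a,b]=(-1)^{\operatorname{inv}(a,b)}\,v(a\cup b)\qquad(a\subseteq X,\ b\subseteq\bar X),$$
where $\operatorname{inv}(a,b)$ counts the pairs $(x,y)\in a\times b$ with $x>y$.

**Lemma 4.4.** *For every $v\in\Lambda\mathbb R^n$ there is a set $X\subseteq[n]$ with*
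$$\|v_X\|_{op}^4\le\sqrt2\sum_{T,T'}v(T)^2\,v(T')^2\,2^{-|T\triangle T'|/2}.$$

*Proof.* Choose $X$ uniformly at random. We bound the expectation of
$$\operatorname{tr}\big((v_Xv_X^T)^2\big)=\sum_{a,a',b,b'}v_X[a,b]\,v_X[a',b']\,v_X[a',b]\,v_X[a,b'],$$
which is at least $\|v_X\|_{op}^4$.

The terms correspond bijectively to the pairs $T=a\cup b$, $T'=a'\cup b'$. Put $C=T\cap T'$, $D=T\triangle T'$, $z=T\cap D$ and $Y=D\cap X$. Then
$$a\triangle a'=Y,\quad b\triangle b'=D\setminus Y,\quad a'\cup b=T\triangle Y,\quad a\cup b'=T'\triangle Y.$$
Since $\operatorname{inv}$ is bilinear modulo $2$, the term equals $\psi(z)\,\psi(z\triangle Y)\,\omega(Y)$, where
$$\psi(z)=v(C\cup z)\,v(C\cup(D\setminus z)),\qquad\omega(Y)=(-1)^{\operatorname{inv}(Y,D\setminus Y)}.$$

Fix $C$ and $D$. The set $Y$ is a uniform subset of $D$. The expected contribution of $(C,D)$ is thus the quadratic form, at $\psi$, of a convolution operator on $\mathbb F_2^D$. Its eigenvalues are $\mathbb E_Y\,\omega(Y)\xi(Y)$, where $\xi$ ranges over the characters.

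We have $\operatorname{inv}(Y,D\setminus Y)=\operatorname{inv}(Y,D)-\binom{|Y|}2$, and the first term is linear in $Y$. Up to a character, $\omega(Y)$ therefore equals
$$(-1)^{\binom{|Y|}2}=\operatorname{Re}\big((1-\mathrm i)\,\mathrm i^{|Y|}\big).$$
For every character, $\mathbb E_Y\,\mathrm i^{|Y|}\xi(Y)$ is a product of $|D|$ factors $(1\pm\mathrm i)/2$. So all eigenvalues have absolute value at most $\sqrt2\cdot2^{-|D|/2}$.

The contribution of $(C,D)$ is at most $\sqrt2\cdot2^{-|D|/2}\sum_z\psi(z)^2$. Summing over $C$ and $D$ gives the claim. ∎

**Lemma 4.5.** *Fix $1\le c<4$. If $\sigma\in S_n$ is $c$-spread, $n$ is large and $n/M\le k\le n/2$, then $\|E_k\|_F^2\le2^{-\Omega(n)}$.*

*Proof.* Let $q$ be the largest even integer with $2^q\le\sqrt n$. Spreadness gives $\Pr[\sigma=\pi]\le4^{n+1}/n!$ for each $\pi$. Hence every real function $f$ satisfies
$$|\mathbb Ef(\sigma)|\le2^{o(n)}\big(\mathbb E_\pi f(\pi)^q\big)^{1/q},\tag{3}$$
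where $\pi$ is uniform on $S_n$.

For $X\subseteq[n]$, let $Q_X$ be the average of $(\Lambda P_\pi)^{\otimes q}$ over the permutations $\pi$ of $X$. It is the orthogonal projection of $(\Lambda\mathbb R^X)^{\otimes q}$ onto the invariant vectors. The group permutes the basis up to signs, so each orbit of $q$-tuples of subsets supports at most one dimension of invariants. An orbit is determined by the $2^q$ cell sizes of a Venn diagram. Therefore
$$\operatorname{rank}Q_X\le\rho:=(n+1)^{\sqrt n}=2^{o(n)}.\tag{4}$$

*Trace norm.* Choose $O$ with $\|O\|_{op}\le1$ and $\langle O,E_k\rangle=\|E_k\|_{tr}$, and extend it by zero to $\Lambda\mathbb R^n$. Then
$$\mathbb E_\pi\langle O,\Lambda P_\pi\rangle^q=\langle O^{\otimes q},Q_{[n]}\rangle\le\rho.$$
By (3), $\|E_k\|_{tr}\le2^{o(n)}$.

*Operator norm.* Let $s=\|E_k\|_{op}\le1$. We may assume $s>0$. Take unit vectors $u,v$ with $E_k^Tu=sv$. For every $X$,
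$$\mathbb E_\pi\langle u,(\Lambda P_\pi)v\rangle^q\le\|Q_{[n]}v^{\otimes q}\|\le\|Q_X\,v_X^{\otimes q}\,Q_{\bar X}\|_F\le\sqrt\rho\,\|v_X\|_{op}^q.$$
The middle inequality holds because every vector invariant under $S_n$ is invariant under the permutations preserving $X$. The last one uses (4). By (3), we get $s\le2^{o(n)}\|v_X\|_{op}$ for every $X$.

By Fact 2.3, the entries of $E_k$ have absolute value at most $2^{-\beta n}$, for some $\beta=\beta(c)>0$. Each column has absolute sum at most $1$, and hence squared length at most $2^{-\beta n}$. It follows that $v(S)^2\le2^{-\beta n}/s^2$ for all $S$.

Choose $0<\delta<1/2$ with $h(\delta)\le\beta/2$. Take $X$ from Lemma 4.4, and split the sum there according to whether $|T\triangle T'|>\delta n$. This gives
$$s^4\le2^{o(n)}\big(2^{-\delta n/2}+2^{-\beta n/2}/s^2\big).$$
Multiplying by $s^2\le1$ shows that $s\le2^{-\Omega(n)}$. The lemma follows from $\|E_k\|_F^2\le s\,\|E_k\|_{tr}$. ∎

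*Proof of Theorem 1.3.* Combine Lemmas 4.3 and 4.5. The finitely many small $n$ are absorbed into $C$, since always $\|E_k\|_F^2\le\binom nk$. ∎

## 5 Finding a Hamiltonian pair

We now prove Theorem 1.2. Fix $1\le c<4$, and let $\sigma$ be $c$-spread. For a set $\mathcal E$ with $\Pr[\sigma\in\mathcal E]\ge n^{-2\sqrt n}$, split $W_{\mathcal E}=W'+W''$ by Lemma 2.4 with $\kappa=100$. Put $R_{\mathcal E}=\Pi W'\Pi$. Then
$$\|R_{\mathcal E}\|_F\le10\qquad\text{and}\qquad\|W''\|_1=o(n).\tag{5}$$

### 5.1 A spectral gap

**Lemma 5.1.** *There is $\delta=\delta(c)>0$ such that, for large $n$, every such $\mathcal E$ satisfies $\|R_{\mathcal E}\|_{op}\le1-\delta$.*

*Proof.* Suppose that $\lambda=\|R_{\mathcal E}\|_{op}>1-\delta\ge1/2$. Take corresponding singular vectors $u,v$, scaled to have squared length $n$. Both have coordinate sum zero.

Each row of $W'$ has squared length at most $100/n$, so the coordinates of $W'v$ have absolute value at most $10$. From $\lambda u=\Pi W'v$ we get $|u_i|\le40$ for all $i$, and likewise $|v_i|\le40$. By (5), $u^TW_{\mathcal E}v\ge\lambda n-o(n)$. Hence
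$$\mathbb E\Big[\sum_i(u_i-v_{\sigma(i)})^2\ \Big|\ \sigma\in\mathcal E\Big]=2n-2u^TW_{\mathcal E}v\le3\delta n.\tag{6}$$

Since $\sum_i|u_i|\ge n/40$, the positive and negative parts of $u$ each have sum at least $n/80$. So at least $n/6400$ coordinates exceed $1/160$, and at least $n/6400$ are below $-1/160$.

Choose $y\in[-1/160,1/160]$ uniformly, and put $T=\{i:u_i>y\}$ and $S=\{i:v_i>y\}$. Both $T$ and its complement have size at least $n/6400$. The threshold separates $u_i$ from $v_{\sigma(i)}$ with probability at most $80|u_i-v_{\sigma(i)}|$. By (6) and Cauchy–Schwarz, some $y$ satisfies
$$\mathbb E\big[\,|\sigma(T)\triangle S|\ \big|\ \sigma\in\mathcal E\big]\le80\sqrt{3\delta}\,n.$$

Put $\varepsilon=160\sqrt{3\delta}$. Markov's inequality gives
$$\Pr\big[\,|\sigma(T)\triangle S|\le\varepsilon n\big]\ge\tfrac12n^{-2\sqrt n}=2^{-o(n)}.$$
By Fact 2.3, the same probability is at most $2^{h(\varepsilon)n}\cdot4(n+1)(c/4)^{n/6400}$. This is exponentially small when $\delta$ is small enough in terms of $c$, a contradiction. ∎

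### 5.2 Putting things together to prove Theorem 1.2

Let $\bar g_k$ be the expectation of $g_k$ from Fact 2.2, and let $\tilde E_k=\mathbb E\Lambda^kP_\tau$. By independence,
$$\bar g_k=\big\langle\Lambda^k\Pi\cdot E_k\cdot\Lambda^k\Pi,\ \Lambda^k\Pi\cdot\tilde E_k\cdot\Lambda^k\Pi\big\rangle.$$
The matrix $\Lambda^k\Pi$ is an orthogonal projection, so Theorem 1.3 gives $|\bar g_k|\le C2^{-\eta k}$ for $k\le n/2$. For any constant $\ell$ and large $n$, Fact 2.2 and the sign condition yield
$$n\Pr[\sigma\cup\tau\text{ is Hamiltonian}]\ge2\sum_{k\le\ell}(-1)^k\bar g_k-2\sum_{k>\ell}C2^{-\eta k}.\tag{7}$$

Apply Lemma 2.5 to $\sigma$ with $j=\ell$, and let $k\le\ell$. By (5),
$$\|\Lambda^kW_{\mathcal E}-\Lambda^kW'\|_1\le kn^{k-1}\|W''\|_1=o(n^k).$$
Hence $\|E_k-\mathbb E\Lambda^kW'\|_1=o(n^k)$. Both matrices have entries $O(n^{-k})$, so $\|E_k-\mathbb E\Lambda^kW'\|_F=o(1)$.

Write $R=R_{\mathcal E}$, and construct $\tilde R$ from $\tau$ in the same way, independently. All Frobenius norms involved are bounded, so
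$$\bar g_k=\mathbb E\langle\Lambda^kR,\Lambda^k\tilde R\rangle+o(1)\qquad(k\le\ell).$$
By (5) and Fact 2.1, $|\langle\Lambda^kR,\Lambda^k\tilde R\rangle|\le100^k/k!$ for every $k$. Therefore
$$\sum_{k\le\ell}(-1)^k\bar g_k\ge\mathbb E\det(I-R\tilde R^T)-\sum_{k>\ell}\frac{100^k}{k!}-o(1).\tag{8}$$

The matrix $N=R\tilde R^T$ has trace norm at most $100$, and operator norm at most $1-\delta$ by Lemma 5.1. Thus $|\operatorname{tr}N^i|\le100(1-\delta)^{i-1}$, and
$$\det(I-N)=\exp\Big(-\sum_{i\ge1}\frac{\operatorname{tr}N^i}{i}\Big)\ge e^{-100/\delta}=:\gamma.$$

The constant $\gamma$ does not depend on $\ell$. Choose $\ell$ so that $\sum_{k>\ell}(C2^{-\eta k}+100^k/k!)\le\gamma/4$. By (7) and (8),
$$n\Pr[\sigma\cup\tau\text{ is Hamiltonian}]\ge\tfrac32\gamma-o(1)\ge\gamma$$
for large $n$. The failure for $c=4$ was shown in Section 3. ∎

## 6 Conclusions

Theorem 1.1 determines the exponential base, but we have not estimated the $o(n)$ term. It is natural to ask whether $\chi(B_n)\ge4^n/n^{O(\log n)}$.

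The labeling problem is not settled by our result. The least $d$ for which $K_{n,n}$ has a cycle-free labeling by $\mathbb F_2^d$ lies between $(2-o(1))n$ and, for powers of two, $3n$. By Lemma 3.1, a better leading constant in the lower bound must use the linearity of the labeling, and not only the coloring of $B_n$ that it induces.

## A Proof of Theorems 1.1 and 1.4 from Theorem 1.2

*Proof of Theorem 1.1.* Fix $1<c<4$, and take $n_0\ge3$ from Theorem 1.2. Let $A$ be a nonempty independent set in $B_n$. Losing a factor of at most $2$, we may assume that all its members have the same sign. For a matching $F$, put
$$d(F)=\frac{|\{\sigma\in A:F\subseteq\sigma\}|}{(n-|F|)!}\le1.$$
If $|F|<n$, then $d(F)$ is the average of $d$ over the one-edge extensions of $F$ at any fixed uncovered vertex.

Among the matchings for which $m=n-|F|$ is odd, choose one that maximizes $d(F)c^{-|F|}$. Comparing with the empty matching or the best single edge shows that this maximum is at least $|A|/(c\cdot n!)$.

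Delete $F$ from the members of $A$ that contain it. This gives an independent set $A'$ in $B_m$ whose members all have the same sign. For $\sigma$ uniform on $A'$ and a matching $F'$ on the remaining vertices,
$$(m)_{|F'|}\Pr[F'\subseteq\sigma]=d(F\cup F')/d(F).$$
If $|F'|$ is even, this ratio is at most $c^{|F'|}$ by maximality. If $|F'|<m$ is odd, averaging over one-edge extensions bounds it by $c^{|F'|+1}$. If $|F'|=m$, deleting one edge of $F'$ leaves the ratio unchanged. So $\sigma$ is $c$-spread.

Since $m$ is odd, two independent copies of $\sigma$ satisfy the sign condition of Theorem 1.2. If $m\ge n_0$, two members of $A'$ would form a Hamiltonian cycle and hence be adjacent. Thus $m<n_0$, and
$$|A|/n!\le c^{1-|F|}\le c^{\,n_0-n}.$$
This is the upper bound on $\alpha(B_n)$.

Every balanced bipartition of $K_{2n}$ induces a copy of $B_n$ in $G_n$, and these copies cover all vertices equally often. The independence ratio of $G_n$ is therefore at most that of $B_n$. The independence ratio of any graph is at least $1/\chi$, so the remaining claims follow from Lemma 3.1. ∎

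*Proof of Theorem 1.4.* Color each perfect matching by the sum of its labels. The colors of adjacent matchings differ by the alternating sum around one cycle, so the coloring is proper. Hence $|\Gamma|\ge\chi(B_n)\ge4^{n-o(n)}$. ∎
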